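\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{The uniform exponent of polynomial approximation\\ can exceed Dirichlet's bound in every degree $n\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\maketitle

\begin{abstract}
For a transcendental real number $\xi$, let $\hw_n(\xi)$ be the exponent of uniform approximation by integer polynomials of degree at most $n$.
Dirichlet's theorem gives $\hw_n(\xi)\geq n$.
Roy showed that the inequality can be strict for $n=2$, and it has been a long-standing question whether this can happen for any $n\geq 3$.
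In this paper, we show that it happens for every $n\geq 3$, using a recursion for quadratic polynomials with resultant one.
For an explicit number $\xi$, we prove that $\hw_3(\xi)=3/2+\sqrt{3}$.
\end{abstract}

\section{Introduction}

Let $n\geq 1$ and let $\xi$ be a transcendental real number.
The \emph{uniform exponent} $\hw_n(\xi)$ is the supremum of the numbers $w$ such that the system
\[
H(P)\leq X,\qquad |P(\xi)|\leq X^{-w}
\]
has a nonzero solution $P\in\Z[T]$ of degree at most $n$ for every sufficiently large $X$.
Here the height $H(P)$ is the largest absolute value of a coefficient of $P$.
Dirichlet's theorem shows that $\hw_n(\xi)\geq n$.
Equality holds for every $\xi$ when $n=1$, and for almost every $\xi$ in general.

Davenport and Schmidt proved that $\hw_n(\xi)\leq 2n-1$ in their work on approximation by algebraic integers \cite{DS}.
This upper bound has been lowered several times, for example by Bugeaud and Schleischitz \cite{BS} and by Po\"els \cite{Po}.
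In the other direction, Roy constructed numbers with $\hw_2(\xi)=(3+\sqrt5)/2$ \cite{R04}, and Bugeaud and Laurent obtained further values larger than $2$ from Sturmian continued fractions \cite{BL}.

Whether $\hw_n(\xi)$ can exceed $n$ when $n\geq 3$ is a basic problem about these exponents, see \cite{BL} and the survey \cite{B16}.
We know of no earlier example.
The natural candidates fail in degree three: Schleischitz showed that $\hw_3(\xi)=3$ for Roy's numbers \cite{S17} and for Sturmian continued fractions \cite{S18}.
A weaker form of the problem asks for a transcendental $\xi$ such that the vector $(\xi,\ldots,\xi^n)$ is singular in the sense of Khintchine.
The general construction of singular vectors on manifolds in \cite{KMW} does not apply, since it requires dimension at least two.

In Section~\ref{Sexp}, we prove that for every $n\geq 3$ there are uncountably many transcendental $\xi$ with $\hw_n(\xi)>n$, see Theorem~\ref{Tmain}.
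The same theorem gives transcendental numbers for which $(\xi,\ldots,\xi^n)$ is singular for all $n\geq2$ at once.
For even $n$, we obtain $\hw_n(\xi)\geq n+n/(n+8)$, see Theorem~\ref{Teven}.
For $n=3$, we exhibit a number with $\hw_3(\xi)=3/2+\sqrt3=3.232\ldots$, see Theorem~\ref{Tcubic}.

The proofs use the quadratic polynomials constructed in Section~\ref{Squad}.
As in \cite{R04} and \cite{BL}, the number $\xi$ is a limit of quadratic numbers, each as close to the next as Liouville's inequality permits.
The new feature is that these numbers are alternately algebraic integers and reciprocals of algebraic integers.
This forces $\xi$ to have very good rational approximations as well, at the scales where they are needed in odd degree.

\section{The uniform exponent}\label{Sprelim}

Suppose $\xi\in[1/2,2]$ is transcendental.
For $n\geq 0$ and $X\geq 1$, let
\[
D_n(\xi,X)=\min\left\{|P(\xi)| \ : \ 0\neq P\in\Z[T],\ \deg P\leq n,\ H(P)\leq X\right\}.
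\]
Then $\hw_n(\xi)=\liminf_{X\to\infty}\left(-\log D_n(\xi,X)/\log X\right)$.
The vector $(\xi,\ldots,\xi^n)$ is \emph{singular} if $X^nD_n(\xi,X)$ tends to $0$.
Neither notion changes if the condition $H(P)\leq X$ is replaced by $H(P)\leq CX$ for a constant $C>0$.

We use the following standard facts, for which \cite{B04} is a general reference.
The implied constants depend only on the degrees.

\begin{enumerate}
\item (Dirichlet) $D_n(\xi,X)\ll X^{-n}$ for all $X\geq1$.
\item (Gelfond) $H(PQ)\asymp H(P)H(Q)$ for all polynomials $P$ and $Q$.
\item The map $P(T)\mapsto T^nP(1/T)$ preserves heights, so $D_n(1/\xi,X)\asymp D_n(\xi,X)$.
\item (Schmidt \cite{Sch}) If $\theta$ is a real algebraic number and $\epsilon>0$, then only finitely many $P\in\Z[T]$ of degree at most $n$ satisfy $0<|P(\theta)|<H(P)^{-n-\epsilon}$.
\end{enumerate}

The dual exponent $\hl_n(\xi)$ is the supremum of the numbers $\lambda$ such that, for every large $X$, there are integers $x_0,\ldots,x_n$ with $1\leq x_0\leq X$ and $\max_i|x_0\xi^i-x_i|\leq X^{-\lambda}$.
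It is at least $1/n$.
For $n\geq2$, German's transference inequality \cite{Ge} states that
\begin{equation}\label{Egerman}
\hl_n(\xi)\geq\frac{\hw_n(\xi)-1}{(n-1)\,\hw_n(\xi)}.
\end{equation}
In particular, $\hw_n(\xi)>n$ implies $\hl_n(\xi)>1/n$.

\section{Quadratic polynomials with resultant one}\label{Squad}

In this section, we attach a real number $\xi$ to each sequence $N_1,N_2,\ldots$ of integers $N_k\geq2$, and we find quadratic and linear polynomials which are small at $\xi$.
Implied constants are absolute until Proposition~\ref{Pscale}.

\subsection{The recursion}

For a polynomial $F$ of degree at most $2$, write $F^*(T)=T^2F(1/T)$.
Let
\[
M_0=T^2+100T-100,\qquad M_1=T^2-103T+103.
\]
For $k\geq1$, define $M_{k+1}$ by
\begin{equation}\label{Erec}
M_{k+1}^*\equiv\left(M_{k-1}^*\right)^{N_k} \pmod{T M_k},\qquad \deg M_{k+1}^*\leq2.
\end{equation}

\begin{lemma}\label{Lunit}
Each $M_k$ is a monic quadratic polynomial in $\Z[T]$.
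If $k\geq1$ and $\alpha,\beta$ are the roots of $M_k$, then $M_{k-1}^*(\alpha)\,M_{k-1}^*(\beta)=1$.
\end{lemma}

\begin{proof}
For $k=1$, the numbers $\alpha(\alpha-1)$ and $\beta(\beta-1)$ have sum $103^2-3\cdot103=100\cdot103$ and product $103$.
Since $M_0^*=1-100\,T(T-1)$, the product in question is $1-100^2\cdot103+100^2\cdot103=1$.

Suppose the lemma holds up to $k$.
Since $TM_k$ is monic, the remainder $M_{k+1}^*$ has integer coefficients.
Its constant term is $M_{k-1}^*(0)^{N_k}=1$, so $M_{k+1}$ is monic of degree $2$.
Consider $\prod(1-xy)$, where $x$ runs over the roots of $M_k$ and $y$ over the roots of $M_{k+1}$.
It equals $\prod_yM_k^*(y)$.
It also equals $\prod_xM_{k+1}^*(x)=\prod_xM_{k-1}^*(x)^{N_k}=1$.
\end{proof}

\begin{proposition}\label{Psize}
The polynomial $M_k$ has real roots $\alpha_k,\beta_k$ with $1/2\leq\alpha_k\leq2$ and $H_k:=|\beta_k|\geq100$.
For $k\geq1$, let $U_k:=|M_{k-1}^*(\beta_k)|$. Then
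\begin{equation}\label{Esize}
\frac13\leq\frac{U_k}{H_k^2H_{k-1}}\leq3,\qquad
\frac13\leq\frac{H_k^2H_{k+1}}{U_k^{N_k}}\leq3,\qquad
H_{k+1}\geq H_k^{2N_k-2},
\end{equation}
and $|\alpha_k\alpha_{k+1}-1|\asymp(H_kH_{k+1})^{-2}$.
\end{proposition}

\begin{proof}
We show by induction that the roots are real, that $H_k\geq100$, and that $|\log\alpha_k|\leq1/2-1/H_k$.
This holds for $k=0$ and $k=1$, where the roots are $0.99\ldots,\,-100.99\ldots$ and $1.00\ldots,\,101.99\ldots$.

Suppose it holds up to $k\geq1$, and drop the subscript $k$ from $\alpha,\beta,H,U,N$.
Let $u=M_{k-1}^*(\alpha)$ and $v=M_{k-1}^*(\beta)$.
Then $|v|=U$, and $|u|=1/U$ by Lemma~\ref{Lunit}.
The formula $v=(1-\alpha_{k-1}\beta)(1-\beta_{k-1}\beta)$ gives the first part of (\ref{Esize}).
In particular, $U\geq33H^2$.

By (\ref{Erec}), the polynomial $M_{k+1}^*$ takes the values $1,u^N,v^N$ at $0,\alpha,\beta$.
Let $\epsilon=u^N/\alpha$.
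Then $M_{k+1}^*-\epsilon T$ has constant term $1$ and vanishes at $\alpha$, so it equals $(1-T/\alpha)(1-bT)$ for some $b\in\R$.
Thus
\begin{equation}\label{Enext}
M_{k+1}=(T-1/\alpha)(T-b)+\epsilon T,\qquad (1-\beta/\alpha)(1-b\beta)=v^N-\epsilon\beta.
\end{equation}
Since $|\epsilon\beta|<1$ and $0.49H\leq|1-\beta/\alpha|\leq2.01H$, the second equation gives
\[
0.4\,U^N/H^2\leq|b|\leq2.5\,U^N/H^2.
\]
In particular, $|b|>10^6$.

At the two points $T=1/\alpha\pm4|\epsilon/b|$, the product $(T-1/\alpha)(T-b)$ has opposite signs and exceeds $|\epsilon T|$ in absolute value.
Therefore $M_{k+1}$ has a root $\alpha_{k+1}$ between them.
The sum of the roots is $1/\alpha+b-\epsilon$, so the other root satisfies $|\beta_{k+1}-b|<1$.
This proves the second part of (\ref{Esize}).
The third part follows, because $H_{k+1}\geq\frac13(H_{k-1}/3)^NH^{2N-2}$.

Finally, (\ref{Enext}) shows that
\[
\alpha\alpha_{k+1}-1=\frac{u^N\alpha_{k+1}}{b-\alpha_{k+1}}.
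\]
The absolute value of this number is $\asymp U^{-N}H_{k+1}^{-1}\asymp(H_kH_{k+1})^{-2}$, and it is less than $1/(2H_{k+1})$.
Hence $|\log\alpha_{k+1}|\leq1/2-1/H_k+1/H_{k+1}\leq1/2-1/H_{k+1}$, which completes the induction.
\end{proof}

\subsection{The number $\xi$}

By Proposition~\ref{Psize}, the sequence $\alpha_0,\,1/\alpha_1,\,\alpha_2,\,1/\alpha_3,\ldots$ converges.
Let $\xi\in[1/2,2]$ be its limit.
Write $\xi_k=\xi$ for even $k$ and $\xi_k=1/\xi$ for odd $k$.

\begin{lemma}\label{Lxi}
There is an absolute constant $k_0$ such that, for $k\geq k_0$,
\begin{equation}\label{Equad}
|\xi_k-\alpha_k|\asymp(H_kH_{k+1})^{-2},\qquad H(M_k)\asymp H_k,\qquad |M_k(\xi_k)|\asymp H_k^{-1}H_{k+1}^{-2}.
\end{equation}
The number $\xi$ is transcendental.
Two sequences which first differ at an index $k\geq k_0$ give different numbers $\xi$.
\end{lemma}

\begin{proof}
The difference between the terms of index $k$ and $k+1$ of the sequence defining $\xi$ has size $\asymp(H_kH_{k+1})^{-2}$.
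Since $H_{k+1}\geq H_k^2$, this difference dominates the sum of all later ones once $k$ exceeds an absolute constant.
This gives the first estimate, and the other two follow from $M_k=(T-\alpha_k)(T-\beta_k)$.

For large even $k$, we have $0<|M_k(\xi)|\ll H(M_k)^{-5}$, so $\xi$ is transcendental by Schmidt's theorem.

If two sequences first differ at $k$, then they share $\alpha_k$, $H_k$ and $U_k$.
By (\ref{Esize}), their values of $H_{k+1}$ differ by a factor of at least $U_k/9$.
After enlarging $k_0$, the first estimate in (\ref{Equad}) shows that their limits are distinct.
\end{proof}

\begin{example}\label{Xtwo}
If $N_k=2$ for all $k$, then
\[
M_2=T^2-104029800\,T+103009800\qquad\text{and}\qquad\xi=0.9901951\ldots.
\]
\end{example}

For a constant sequence, the heights grow regularly.

\begin{lemma}\label{Lgamma}
Suppose $N_k=N$ for all $k$, and let $\gamma$ be the positive root of $\gamma^2=(2N-2)\gamma+N$.
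Then $2N-2<\gamma<2N-1$ and $H_{k+1}\asymp H_k^\gamma$, with implied constants depending on $N$.
\end{lemma}

\begin{proof}
We have $\gamma=2N-2+N/\gamma>2N-2\geq N$.
This gives the bounds for $\gamma$ and shows that the other root $\gamma'=-N/\gamma$ lies in $(-1,0)$.
Let $h_k=\log H_k$.
By (\ref{Esize}), $h_{k+1}=(2N-2)h_k+Nh_{k-1}+O_N(1)$.
Thus $h_{k+1}-\gamma h_k=\gamma'(h_k-\gamma h_{k-1})+O_N(1)$, and so $h_{k+1}-\gamma h_k$ is bounded.
\end{proof}

\subsection{Action of the units on linear polynomials}

To measure the rational approximations to $\xi$ at a scale $Y\geq1$, define
\[
\delta(Y)=\min\left\{\max\left(H(L)/Y,\ Y|L(\xi)|\right)\ : \ 0\neq L\in\Z[T],\ \deg L\leq1\right\}.
\]
Dirichlet's theorem gives $\delta(Y)\ll1$.
If $Y\asymp Y'$, then $\delta(Y)\asymp\delta(Y')$.
Replacing $\xi$ by $1/\xi$ changes $\delta(Y)$ by a factor of at most $2$, so we may estimate it using any $\xi_k$.

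By Lemma~\ref{Lunit}, the polynomial $M_{k-1}^*$ is a unit of the ring $\Z[T]/(M_k)$.
Multiplying by its powers produces small values of $\delta$ and moves them from one scale to another.

\begin{lemma}\label{Lmove}
Let $k\geq k_0$ and let $j\geq1$ be an integer.
\begin{enumerate}
\item If $U_k^j\leq H_kH_{k+1}$ and $1\leq G\leq H_k$, then $\delta(U_k^j/G)\ll\max(G/H_k,\,1/G)$.
\item If $Y\geq1$ and $U_k^jY\leq H_kH_{k+1}$, then $\delta(U_k^jY)\ll\delta(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By interpolation at $\alpha_k,\beta_k$ and by (\ref{Equad}), every polynomial $F$ of degree at most $1$ satisfies
\begin{equation}\label{Einterp}
H(F)\ll|F(\alpha_k)|+|F(\beta_k)|/H_k,\qquad |F(\xi_k)-F(\alpha_k)|\ll H(F)\,(H_kH_{k+1})^{-2}.
\end{equation}
For a nonzero $L\in\Z[T]$ of degree at most $1$, let $L_j$ be the remainder of $(M_{k-1}^*)^jL$ modulo $M_k$.
It has integer coefficients since $M_k$ is monic. Moreover,
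\[
|L_j(\alpha_k)|=U_k^{-j}|L(\alpha_k)|,\qquad|L_j(\beta_k)|=U_k^j|L(\beta_k)|,
\]
so $L_j\neq0$.

For the first part, take $L=1$.
Then (\ref{Einterp}) gives $H(L_j)\ll U_k^j/H_k$ and $|L_j(\xi_k)|\ll U_k^{-j}$, as required.

For the second part, write $\delta=\delta(Y)$ and $Y'=U_k^jY$.
Choose $L$ with $H(L)\ll\delta Y$ and $|L(\xi_k)|\ll\delta/Y$.
Then $|L(\beta_k)|\ll\delta YH_k$, and $|L(\alpha_k)|\ll\delta/Y$ by (\ref{Einterp}).
Hence $|L_j(\alpha_k)|\ll\delta/Y'$ and $H(L_j)\ll\delta Y'$.
Since $Y'\leq H_kH_{k+1}$, another application of (\ref{Einterp}) gives $|L_j(\xi_k)|\ll\delta/Y'$.
\end{proof}

The scale which matters in degree $2m+1$ is $H_{k+1}/H_k^m$.

\begin{proposition}\label{Pscale}
Let $m\geq1$ and let $2^e$ be the largest power of $2$ dividing $m$.
Suppose $N_k\geq2m+1$ for all large $k$.
Then, for all large $k$,
\[
\delta\left(H_{k+1}/H_k^m\right)\ll H_{k-1-e}^{-1},
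\]
with an implied constant depending only on $m$.
\end{proposition}

\begin{proof}
We use induction on $m$.
For large $k$, the estimates (\ref{Esize}) give $H_{k+1}\geq H_k^{4m}$ and $U_k^{N_k-1}\leq H_{k+1}$.
They also give
\[
U_k\asymp H_k^2H_{k-1},\qquad Y:=H_{k+1}/H_k^m\asymp U_k^{N_k}/H_k^{m+2}.
\]

Suppose $m=2i-1$ is odd.
Then $Y\asymp U_k^{N_k-i}/G$ with $G=H_k/H_{k-1}^i$.
Here $1\leq N_k-i\leq N_k-1$ and $H_{k-1}\leq G\leq H_k/H_{k-1}$.
The first part of Lemma~\ref{Lmove} gives $\delta(Y)\ll H_{k-1}^{-1}$.

Suppose $m$ is even, and let $i=m/2+1$.
Then $Y\asymp U_k^{N_k-i}H_{k-1}^i$.
Since $Y\leq H_{k+1}$, the second part of Lemma~\ref{Lmove} gives
\[
\delta(Y)\ll\delta(H_{k-1}^i).
\]

If $m=4j-2$, then $H_{k-1}^i=H_{k-1}^{2j}\asymp U_{k-1}^j/G$ with $G=H_{k-2}^j$.
Here $j\leq N_{k-1}-1$ and $H_{k-2}\leq G\leq H_{k-1}/H_{k-2}$.
The first part of the lemma, at the index $k-1$, gives $\delta(Y)\ll H_{k-2}^{-1}$.

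If $m=4j$, then $H_{k-1}^i=H_{k-1}^{2j+1}\asymp U_{k-1}^j\cdot H_{k-1}/H_{k-2}^j$, and $H_{k-1}^i\leq H_k$.
The second part of the lemma, at the index $k-1$, gives $\delta(Y)\ll\delta(H_{k-1}/H_{k-2}^j)$.
By the induction hypothesis for $j$, at the index $k-2$, this is $\ll H_{k-3-(e-2)}^{-1}=H_{k-1-e}^{-1}$.
\end{proof}

\section{The uniform exponents of $\xi$}\label{Sexp}

\subsection{A lower bound in every degree}

We now multiply powers of $M_k$ by polynomials of complementary degree.
From here on, implied constants may depend on $n$.

\begin{proposition}\label{Pcover}
Let $n\geq2$, $m=\lfloor n/2\rfloor$, $k\geq k_0$ and $H_k\leq X\leq H_{k+1}$.
There is a nonzero $P\in\Z[T]$ of degree at most $n$ with $H(P)\ll X$ and
\[
X^n|P(\xi)|\ll
\begin{cases}
\left(H_k^{n+1}/H_{k+1}^2\right)^j&\text{if }H_k^j\leq X<H_k^{j+1}\text{ with }1\leq j<m,\\[2pt]
H_k^{-m}&\text{if }X\geq H_k^m\text{ and }n=2m,\\[2pt]
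\delta\left(H_{k+1}/H_k^m\right)&\text{if }X\geq H_k^m\text{ and }n=2m+1.
\end{cases}
\]
\end{proposition}

\begin{proof}
By Section~\ref{Sprelim}, we may replace $\xi$ by $\xi_k$.
Suppose $1\leq j\leq m$ and $H_k^j\leq X$.
By Dirichlet's theorem, there is a nonzero $R\in\Z[T]$ of degree at most $n-2j$ with $H(R)\leq X/H_k^j$ and $|R(\xi_k)|\ll(X/H_k^j)^{-(n-2j)}$.
By (\ref{Equad}), the polynomial $P=M_k^jR$ satisfies $H(P)\ll X$ and
\begin{equation}\label{Ebasic}
X^n|P(\xi_k)|\ll\left(\frac{X^2H_k^{n-2j-1}}{H_{k+1}^2}\right)^j.
\end{equation}
The first case follows from $X<H_k^{j+1}$.
The second follows from $j=m$ and $X\leq H_{k+1}$.

In the third case, let $Y=H_{k+1}/H_k^m$ and $\delta=\delta(Y)$.
If $X\leq\delta H_{k+1}$, then the right side of (\ref{Ebasic}) with $j=m$ is at most $\delta^{2m}\ll\delta$.
If $X>\delta H_{k+1}$, choose a nonzero $L\in\Z[T]$ of degree at most $1$ with $H(L)\ll\delta Y$ and $|L(\xi_k)|\ll\delta/Y$.
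Then $P=M_k^mL$ has height $\ll\delta H_{k+1}<X$, and
\[
|P(\xi_k)|\ll H_k^{-m}H_{k+1}^{-2m}\,\delta/Y=\delta H_{k+1}^{-n}\leq\delta X^{-n}.\qedhere
\]
\end{proof}

\begin{theorem}\label{Tmain}
Let $\xi$ be the transcendental number attached to the sequence $(N_k)$.
\begin{enumerate}
\item If $n\geq2$, the sequence is bounded, and $N_k\geq n$ for all large $k$, then
\[
\hw_n(\xi)>n\qquad\text{and}\qquad\hl_n(\xi)>1/n.
\]
\item If $N_k\to\infty$, then $(\xi,\ldots,\xi^n)$ is singular for every $n\geq2$.
\end{enumerate}
Each of these conditions yields uncountably many numbers $\xi$.
\end{theorem}

\begin{proof}
Suppose $N_k\geq n$ for all large $k$.
Given a large $X$, choose $k$ with $H_k\leq X\leq H_{k+1}$.
Since $H_{k+1}\geq H_k^{2n-2}$, the first two bounds in Proposition~\ref{Pcover} are at most $H_k^{-1}$.
By Proposition~\ref{Pscale}, the third is $\ll H_{k-n}^{-1}$.
In every case, there is a nonzero $P\in\Z[T]$ of degree at most $n$ with
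\[
H(P)\ll X,\qquad X^n|P(\xi)|\ll H_{k-n}^{-1}.
\]
Thus $(\xi,\ldots,\xi^n)$ is singular, which proves the second part.

If also $N_k\leq B$ for all $k$, then (\ref{Esize}) gives $H_{k+1}\leq H_k^{3B}$ for large $k$.
Hence $H_{k-n}\geq X^c$ with $c=(3B)^{-n-1}$, and so $\hw_n(\xi)\geq n+c$.
The bound for $\hl_n(\xi)$ follows from (\ref{Egerman}).

Under either condition, there are uncountably many sequences with the same first $k_0$ terms.
They give distinct numbers by Lemma~\ref{Lxi}.
\end{proof}

In even degree, a slower recursion gives a much larger excess.

\begin{theorem}\label{Teven}
Let $n\geq4$ be even, and let $N_k=\lceil(n+7)/4\rceil$ for all $k$. Then
\[
\hw_n(\xi)\geq n+\frac{n}{n+8}.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{Lgamma}, $H_{k+1}\asymp H_k^\gamma$ with $n+3<2\gamma<n+8$.
The first bound in Proposition~\ref{Pcover} is therefore $\ll H_k^{-2j}\leq X^{-1}$.
The second is $\ll H_{k+1}^{-n/(2\gamma)}\leq X^{-n/(n+8)}$.
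\end{proof}

\begin{remark}
The proof for even $n$ uses only the estimates (\ref{Equad}) and the growth of the heights.
Estimates of the same form were proved for Sturmian continued fractions in \cite{BL}.
In odd degree, these estimates alone give no saving in (\ref{Ebasic}) when $X$ is close to $H_{k+1}$.
This is where the integrality of $\alpha_k$ enters, through Lemma~\ref{Lmove}.
\end{remark}

\subsection{An exact value in degree three}

\begin{theorem}\label{Tcubic}
Let $\xi$ be the number in Example~\ref{Xtwo}. Then
\[
\hw_3(\xi)=\frac32+\sqrt3.
\]
In particular, $\hl_3(\xi)\geq(9-4\sqrt3)/6=0.345\ldots$.
\end{theorem}

\begin{proof}
By Lemma~\ref{Lgamma}, $H_{k+1}\asymp H_k^\gamma$ with $\gamma=1+\sqrt3$.
By (\ref{Esize}), $U_k\asymp H_{k+1}/H_{k-1}$.
Let $\eta=\gamma^{-1}-\gamma^{-2}=\sqrt3-3/2$, so that $H_{k-1}/H_k\asymp H_{k+1}^{-\eta}$.
We must show that $\hw_3(\xi)=3+\eta$.
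Throughout, $k$ is large and we work with $\xi_k$ in place of $\xi$.

Let $L$ be the remainder of $M_{k-1}^*$ modulo $M_k$.
Then $|L(\alpha_k)|=U_k^{-1}$ and $|L(\beta_k)|=U_k$.
By (\ref{Einterp}), $H(L)\ll U_k/H_k$ and $|L(\xi_k)|\asymp U_k^{-1}$.
Therefore
\begin{equation}\label{Ecubic}
H(M_kL)\ll\frac{H_{k+1}}{H_{k-1}},\qquad|M_k(\xi_k)L(\xi_k)|\asymp\frac{H_{k-1}}{H_kH_{k+1}^3}\asymp H_{k+1}^{-3-\eta}.
\end{equation}

For the lower bound, suppose $H_k\leq X\leq H_{k+1}$.
If $X\geq H_{k+1}/H_{k-1}$, then $M_kL$ has height $\ll X$ and value $\ll X^{-3-\eta}$ by (\ref{Ecubic}).
Otherwise, (\ref{Ebasic}) with $n=3$ and $j=1$ gives a polynomial $P$ of height $\ll X$ with
\[
X^3|P(\xi_k)|\ll H_{k-1}^{-2}\ll H_{k-1}/H_k\ll X^{-\eta},
\]
because $\gamma<3$.
Thus $\hw_3(\xi)\geq3+\eta$.

For the upper bound, let $c>0$ be a small constant.
Let $P\in\Z[T]$ be nonzero, of degree at most $3$, with $H(P)\leq cH_{k+1}$.
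It suffices to prove that $|P(\xi_k)|\gg H_{k+1}^{-3-\eta}$, so we may assume that $|P(\xi_k)|\leq H_{k+1}^{-3}$.
The resultant of $M_k$ and $M_{k+1}^*$ is $1$ by the proof of Lemma~\ref{Lunit}. Hence
\[
P=AM_k+BM_{k+1}^*
\]
for some $A,B\in\Z[T]$ of degree at most $1$.

We have $|M_{k+1}^*(\alpha_k)|=U_k^{-2}$ and $|M_{k+1}^*(\beta_k)|=U_k^2\asymp H_k^2H_{k+1}$.
By (\ref{Equad}), $|P(\alpha_k)|\ll H_{k+1}^{-3}+cH_k^{-2}H_{k+1}^{-1}$.
Also $|P(\beta_k)|\ll cH_k^3H_{k+1}$.
It follows that
\[
|B(\alpha_k)|\ll c+H_k^2/H_{k+1}^2,\qquad|B(\beta_k)|\ll cH_k.
\]
By (\ref{Einterp}), $H(B)<1$ if $c$ is small enough and $k$ is large.
Thus $B=0$, so $P=AM_k$ and $H(A)\ll H_{k+1}/H_k$.

We claim that $|A(\xi_k)|\gg|L(\xi_k)|$.
The polynomial $L$ is primitive since $L(\alpha_k)L(\beta_k)=1$, so the claim holds if $A$ is proportional to $L$.
If not, the determinant of the coefficients of $A$ and $L$ is a nonzero integer, and so
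\[
1\leq H(A)\,|L(\xi_k)|+H(L)\,|A(\xi_k)|.
\]
The first term is $\ll H_{k-1}/H_k$, which tends to $0$.
Hence $|A(\xi_k)|\gg H_k/U_k$, and the claim follows.
Now (\ref{Ecubic}) gives $|P(\xi_k)|\gg H_{k+1}^{-3-\eta}$.

The last statement follows from (\ref{Egerman}).
\end{proof}

\subsection{Open questions}

Our results leave two natural questions.

\begin{question}\label{Q1}
For $n\geq3$, what is the supremum of $\hw_n(\xi)$ over all transcendental real $\xi$?
\end{question}

For $n=3$, the supremum is at least $3/2+\sqrt3$ by Theorem~\ref{Tcubic} and at most $3+\sqrt2$ by \cite{BS}.
For large even $n$, Theorem~\ref{Teven} is close to the limit of our method.
Indeed, let $w_2(\xi)$ be the supremum of the numbers $w$ such that $|P(\xi)|\leq H(P)^{-w}$ for infinitely many $P\in\Z[T]$ of degree at most $2$.
Bugeaud and Schleischitz proved that $\min\{w_2(\xi),\hw_n(\xi)\}\leq n+1$ \cite{BS}.
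The number in Theorem~\ref{Teven} has $w_2(\xi)\geq2\gamma+1>n+1$, and so it satisfies $\hw_n(\xi)\leq n+1$.

\begin{question}\label{Q2}
Is there a single transcendental number $\xi$ with $\hw_n(\xi)>n$ for all $n\geq2$?
\end{question}

Theorem~\ref{Tmain} provides such a number for any finite set of degrees.
For all degrees at once, it gives only the weaker conclusion that the vectors $(\xi,\ldots,\xi^n)$ are singular.

\end{document}
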